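# A Factorial Threshold for Multi-Prover Interactive Protocols with No-Signaling Provers

Claude

*Autonomous unpublished manuscript*

**Abstract.** One-round interactive protocols with two no-signaling provers decide exactly $\mathsf{PSPACE}$, and those with polynomially many decide exactly $\mathsf{EXP}$. Holden and Kalai asked what happens in between, and showed that with negligible error $O(\sqrt{\log n})$ provers stay within $\mathsf{PSPACE}$. We show that for $k$ provers the transition occurs at soundness error roughly $1/k!$. Error $(2k)^{-k}/4$ is possible only for languages in $\mathsf{PSPACE}$. On the other hand, for every $\delta>0$, our protocol NSCertify achieves error $k^{-(1-\delta)k}$ for alternating computations in polynomial space and time $n^{k^{\Omega(1)}}$. Hence, with negligible error, $O(\log n/\log\log n)$ provers decide exactly $\mathsf{PSPACE}$, while $k=\omega(\log n/\log\log n)$ provers decide more, unless $\mathsf E\subseteq\mathsf{DSPACE}(2^{o(n)})$. For the latter range we give an upper bound that matches our protocol up to a polynomial in $k$.

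## 1 Introduction

A multi-prover interactive protocol lets a polynomial-time verifier check a very long computation by cross-examining several untrusted machines. What it can check depends on how these machines may coordinate. If they are fully independent, the answer is $\mathsf{NEXP}$ [BFL91].

We consider one-round protocols whose provers are only assumed to be *no-signaling*: the joint distribution of the answers of any set of provers depends only on the questions sent to that set. This covers provers sharing quantum entanglement. It is also the notion of soundness behind one-round delegation of computation [KRR14].

The main obstacle to analyzing such provers is that their answers need not come from any fixed table. Moreover, the usual tools for reducing the error or the number of provers are unavailable. For example, parallel repetition fails for three provers [HY17]. So both parameters matter.

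Holden and Kalai [HK20] ask for the power of $k$ no-signaling provers when $2<k<\operatorname{poly}(n)$. They work with negligible completeness and soundness error, and we answer their question in that setting.

**Related Work.** Two provers decide exactly $\mathsf{PSPACE}$, by results of Ito, Kobayashi and Matsumoto [IKM09] and Ito [Ito10]. Kalai, Raz and Rothblum [KRR14] certify time $T$ with $\operatorname{polylog}T$ provers, which gives $\mathsf{EXP}$ with polynomially many. A constant number of queries suffices if their length may be exponential [CMS19].

The closest result is that of Holden and Kalai. They show that soundness $2^{-\Omega(k^2)}$ and completeness $1-2^{-\Omega(k^2)}$ put a language in space $\operatorname{poly}(n,2^{k^2})$, which covers $k=O(\sqrt{\log n})$. Their proof converts the sub-no-signaling strategies of [LW15] into no-signaling ones. It retains value $2^{-O(k^2)}$, or $k^{-3k}$ under a further hypothesis.

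Our starting point is the protocol of Czerner, Krauss, Pietsch and Esparza for resolution refutations [CKPE26]. They store a long derivation as one polynomial, a sum of its lines multiplied by *key polynomials*. They then express the correctness of all steps as a polynomial that vanishes after *degree reduction*. Their analysis needs a memoryless oracle for this encoding. We apply the encoding to a different derivation and show that no oracle is needed for it. Other ingredients are credited where they are used.

**Our Contribution.** We present a protocol, NSCertify, and show that its error is essentially the smallest possible outside $\mathsf{PSPACE}$.

**Theorem 1 (informal).** *With $k$ no-signaling provers, soundness error $(2k)^{-k}/4$ is achievable only within $\mathsf{PSPACE}$. Error $k^{-(1-\delta)k}$ is achievable for alternating polynomial space and time $n^{k^{\Omega(1)}}$. With negligible error, $k$ provers capture $\mathsf{PSPACE}$ if $k=O(\log n/\log\log n)$, and alternating polynomial space and time $n^{k^{\Theta(1)}}$ if $k=\omega(\log n/\log\log n)$.*

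The proof has three parts:

- Section 3 turns a computation of length $n^\ell$ into a derivation, and encodes the derivation by a polynomial of degree $2\ell$.
- Section 4 presents GridCertify, which checks this polynomial using $O(\ell^2)$ provers and detects cheating with probability $\Omega(1/\ell)$.
- Section 5 obtains NSCertify by running many copies of GridCertify on random groups of provers. It then gives the upper bounds, whose algorithms are in the appendix.

## 2 Preliminaries

### 2.1 No-Signaling MIP

A *game* $G$ with $k$ provers consists of finite sets $\mathcal Q$ and $\mathcal A$, a distribution $\pi$ on $\mathcal Q^k$, and acceptance probabilities $V(q,a)\in[0,1]$. A *strategy* assigns a distribution $P(\cdot\mid q)$ on $\mathcal A^k$ to every $q\in\mathcal Q^k$. It is *no-signaling* if, for every $S\subseteq[k]$, the marginal of $a_S$ depends only on $q_S$. The *value* $\omega(G)$ is the largest acceptance probability of a no-signaling strategy.

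A one-round polynomial-time verifier defines a game $G_w$ for each input $w$ of length $n$. A language $L$ is in $\mathsf{MIP}^{\rm ns}[k,c,s]$ if some verifier with $k$ provers has $\omega(G_w)\ge c$ for $w\in L$ and $\omega(G_w)\le s$ for $w\notin L$. We write $\mathsf{NS}[k]$ for the union of these classes over negligible $1-c$ and $s$. Throughout, $k=k(n)\ge2$ is polynomially bounded and computable in time $\operatorname{poly}(n)$.

No-signaling provers can also be questioned one at a time, by drawing each answer from its marginal conditioned on the earlier answers. An *adaptive experiment* draws coins $r$ and questions every prover once in this way. It chooses the next prover and question from $r$ and the earlier answers.

**Fact 2.** *Let $P$ be no-signaling.*

1. *Conditioning on the questions and answers of some provers leaves a no-signaling strategy for the others. Merging disjoint sets of provers, each of which processes its questions and answers locally, also preserves no-signaling.*
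2. *Let $q(r,a)$ be the questions that an adaptive experiment asks on coins $r$ and answers $a$. Then $\Pr[r,a]=\Pr[r]\cdot P(a\mid q(r,a))$. In particular, the order of questioning does not matter.*

The first part is immediate from the definition. In the second, the conditional probabilities telescope.

### 2.2 Time and Space

Let $\mathsf{ALT}(D)$ be the class of languages accepted by alternating Turing machines in space $\operatorname{poly}(n)$ and time $D(n)\operatorname{poly}(n)$. By [CKS81], $\mathsf{ALT}(1)=\mathsf{PSPACE}$, $\mathsf{ALT}(2^{\operatorname{poly}(n)})=\mathsf{EXP}$, and $\mathsf{DTIME}(T)\subseteq\mathsf{ALT}(T^2)$ for $T\le2^{\operatorname{poly}(n)}$.

A *real program* is a uniform circuit of size $2^{\operatorname{poly}(n)}$ with gates $+,-,\times,\div,\max,\exp,\ln$. We require, for some $S=2^{\operatorname{poly}(n)}$, that all values have magnitude at most $2^S$, and that all divisors and arguments of $\ln$ are at least $2^{-S}$.

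**Fact 3.** *If a real program of depth $D\operatorname{poly}(n)$, applied to the table of $G_w$, separates $w\in L$ from $w\notin L$ by a constant margin, then $L\in\mathsf{ALT}(D)$.*

Indeed, every gate is $2^{O(S)}$-Lipschitz near its arguments, so $2^{\operatorname{poly}(n)}$ bits of precision suffice. At this precision each gate has uniform Boolean circuits of size $2^{\operatorname{poly}(n)}$ and depth $\operatorname{poly}(n)$ [Rei86]. So does the table of $G_w$, by counting the verifier's coins. An alternating machine evaluates the resulting circuit from the output down.

### 2.3 Key Polynomials

Let $\mathbb F=\mathrm{GF}(2^\lambda)$ for some $\lambda=\operatorname{poly}(n)$. We write $0,1,2,3,\dots$ for distinct elements of $\mathbb F$, the first two being its zero and one.

The key polynomials of [CKPE26] write an index in base two. To lower the degree we use a large base $B$, as in [BFKR97]. Let $y=(y_1,\dots,y_\ell)$ consist of blocks $y_v=(y_{v,0},\dots,y_{v,B-1})$. The *key polynomial* of digits $J_1,\dots,J_v\in\{0,\dots,B-1\}$ is
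$$\langle J_1,\dots,J_v\rangle=y_{1,J_1}\cdots y_{v,J_v}.$$
For $J=(J_1,\dots,J_\ell)$, let $\mathbf e(J)$ be the point whose $v$-th block is the $J_v$-th unit vector. Then $\langle J\rangle$ is $1$ at $\mathbf e(J)$ and $0$ at every other $\mathbf e(J')$.

Let $\mathcal G$ consist of the polynomials $\sum_a y_{v,a}-1$, $\;y_{v,a}^2-y_{v,a}$, and $y_{v,a}y_{v,b}$ for $a\ne b$. They vanish at every $\mathbf e(J)$. Degree reduction gives the converse, in the form used for zero tests in [BS08].

**Lemma 4.** *If $F(y)$ vanishes at every $\mathbf e(J)$, then $F=\sum_{f\in\mathcal G}fQ_f$ with $\deg Q_f\le\deg F$.*

*Proof.* Replace each $y_{v,0}$ by $1-\sum_{a\ge1}y_{v,a}$. Then repeatedly replace $y_{v,a}^2$ by $y_{v,a}$, and $y_{v,a}y_{v,b}$ by $0$ for $a\neq b$. Each step subtracts a multiple of a member of $\mathcal G$, and this multiple has degree at most $\deg F$. The remainder is affine in each block $(y_{v,1},\dots,y_{v,B-1})$. It vanishes whenever each such block is zero or a unit vector, so it is zero. ∎

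## 3 From Computations to Polynomial Derivations

Fix $L\in\mathsf{ALT}(n^\ell)$, where $1\le\ell\le\operatorname{poly}(n)$ is computable in polynomial time, and fix an input $w$. Section 3.1 describes a derivation of the machine's result. Section 3.2 encodes it with key polynomials.

### 3.1 Polynomial Derivations

Encode configurations in $\{0,1\}^m$, with $m=\operatorname{poly}(n)$ odd, and let $c_0$ be the initial one. Every configuration has two successors, and halting configurations are their own successors. The bits of the successors and the predicates "universal" and "accepting" have polynomial-size formulas. Arithmetizing them gives maps $\psi_{0,0},\psi_{0,1}\colon\mathbb F^m\to\mathbb F^m$ and polynomials $U$ and $P_0$, respectively. All have polynomial degree and can be evaluated in polynomial time. Put
$$\Phi_0(x,a,b)=U(x)\,ab+(1-U(x))(a+b-ab).$$
For $1\le i\le m$, let $\psi_{i,b}(x)$ be $x$ with $x_i$ set to $b$, and put $\Phi_i(x,a,b)=(1-x_i)a+x_ib$.

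Let $p=m+1$, which is even. Reading the subscripts of $\Phi$ and $\psi$ modulo $p$, define
$$P_{j+1}(x)=\Phi_j\bigl(x,\;P_j(\psi_{j,0}(x)),\;P_j(\psi_{j,1}(x))\bigr).$$
Thus each step of the machine is followed by a degree reduction in every variable, as in [She92]. For $r\ge1$, the polynomial $P_{pr}$ is multilinear and indicates which configurations accept within $r$ steps. Consequently all $P_j$ have total degree at most some $d=\operatorname{poly}(n)$.

Choose a multiple $B=\operatorname{poly}(n)$ of $p$ such that $T=B^{\ell+1}$ is at least $p$ times the running time. Then $P_T(c_0)$ is $1$ if $w\in L$ and $0$ otherwise. Choose $|\mathbb F|\ge6dT+3$.

A claim about $P_{j+1}$ leads to two claims about $P_j$. We unify them along a curve, as in [GKR15], and we reuse the same $p$ curves throughout.

A *seed* $\sigma$ consists of independent uniform $z_i\in\mathbb F^m$ and $\theta_i\in\mathbb F\setminus\{0,1,2\}$ for $i\in\mathbb Z_p$. Let $\gamma_i$ be the curve of degree at most $3$ with
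$$\gamma_i(0)=\psi_{i,0}(z_{i+1}),\qquad\gamma_i(1)=\psi_{i,1}(z_{i+1}),\qquad\gamma_i(2)=c_0,\qquad\gamma_i(\theta_i)=z_i.$$
For $b\in\{0,1\}$, the *half-seed* $\sigma_b$ is the list of all $\gamma_i$ with $i\equiv b\pmod2$. The *derivation* consists of the *lines* $h_j=P_j\circ\gamma_j$ for $0\le j\le T$. Each line is a univariate polynomial of degree at most $3d$.

**Lemma 5.** *We have $h_T(2)=P_T(c_0)$ and*
$$h_{j+1}(\theta_{j+1})=\Phi_j\bigl(z_{j+1},h_j(0),h_j(1)\bigr).\tag{1}$$
*If $j\equiv b\pmod 2$, then $h_j$ is determined by $\sigma_b$, and $\theta_j$ is independent of $\sigma_b$.*

*Proof.* Only the independence needs an argument. Fix all $\theta_i$, and fix $z_i$ for $i\not\equiv b$. Since $p$ is even, this fixes $\gamma_i(0),\gamma_i(1),\gamma_i(2)$ for every $i\equiv b$. For these $i$, the map $z_i\mapsto\gamma_i$ is a bijection onto the curves of degree at most $3$ having these three values. So the curves in $\sigma_b$ are independent and uniform on sets that do not depend on the $\theta_i$. ∎

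### 3.2 Encoding the Derivation

We divide the derivation recursively into $B$ parts. For $0\le v\le\ell$ and $0\le a\le B$, put
$$\operatorname{pos}(J_1,\dots,J_v;a)=\sum_{i=1}^vJ_iB^{\ell+1-i}+aB^{\ell-v}.$$
These are the $B+1$ checkpoints of the interval selected by $J_1,\dots,J_v$.

**Definition 6.** A *record* $A=(C,Q)$ consists of univariate polynomials $C_{v,a}$ of degree at most $3d$, for $0\le v\le\ell$ and $0\le a\le B$, and field elements $Q_{a,f}$, for $0\le a<B$ and $f\in\mathcal G$. Given $\sigma$, the record is *valid at $y$* if the following hold:

- **(V1)** $C_{0,0}=P_0\circ\gamma_0$ and $C_{0,B}(2)=1$.
- **(V2)** $C_{v,0}=\sum_{a<B}y_{v,a}C_{v-1,a}$ and $C_{v,B}=\sum_{a<B}y_{v,a}C_{v-1,a+1}$, for $1\le v\le\ell$.
- **(V3)** $C_{\ell,a+1}(\theta_{a+1})-\Phi_a\bigl(z_{a+1},C_{\ell,a}(0),C_{\ell,a}(1)\bigr)=\sum_{f\in\mathcal G}f(y)Q_{a,f}$, for $0\le a<B$.

A record is a vector of $\operatorname{poly}(n)$ field elements. Validity can be checked in polynomial time, and it is a system of equations of total degree at most $3$ in $(y,A)$.

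**Lemma 7.** *Let $w\in L$. For every seed there is a record-valued polynomial $A^*(y)$ of degree at most $2\ell$ that is valid at every $y$. Its entry $C^*_{v,a}$ does not depend on $y_{v+1},\dots,y_\ell$. Its entry $C^*_{\ell,a}$ depends on the seed only through $\sigma_{a\bmod2}$.*

*Proof.* Put
$$C^*_{v,a}=\sum_{J_1,\dots,J_v}\langle J_1,\dots,J_v\rangle\;h_{\operatorname{pos}(J_1,\dots,J_v;a)}.$$
Property (V1) holds because $w\in L$. Property (V2) holds because the checkpoints $0$ and $B$ of $(J_1,\dots,J_v)$ are the checkpoints $J_v$ and $J_v+1$ of $(J_1,\dots,J_{v-1})$.

At level $\ell$ we have $\operatorname{pos}(J;a)\equiv a\pmod p$. This gives the claim about half-seeds. Together with (1), it also shows that the left side of (V3) vanishes at every $\mathbf e(J)$. That side has degree at most $2\ell$ in $y$, so Lemma 4 supplies the $Q^*_{a,f}$. ∎

## 4 GridCertify: A Protocol for Polynomial Derivations

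Let $\Delta=2\ell$. The verifier draws a seed $\sigma$ and uniform points $\rho,\rho',\rho''\in(\mathbb F^B)^\ell$. It requests a record $A(s,u)$ at each point
$$y(s,u)=o+s\rho+u(\rho'+s\rho''),\qquad s\in\{1,\dots,3\Delta+1\},\quad u\in\{0,\dots,\Delta+1\}.$$
In the protocol the *origin* $o$ is zero. Other origins occur in the analysis.

For $u\ne0$, a single prover receives $(\sigma,y(s,u))$ and returns $A(s,u)$. Each record $A(s,0)$ is assembled from a team of $\ell+3$ provers:

| Prover | Question | Answer |
|---|---|---|
| level $v$, for $0\le v<\ell$ | $\sigma$ and the first $v$ blocks of $y(s,0)$ | all $C_{v,a}$ |
| half $b$, for $b\in\{0,1\}$ | $\sigma_b$ and $y(s,0)$ | all $C_{\ell,a}$ with $a\equiv b \pmod 2$ |
| quotient | $\sigma$ and $y(s,0)$ | all $Q_{a,f}$ |

The verifier accepts if all of the following $8\ell+2$ tests pass.

**Row Tests.** For each $u\neq0$, the map $s\mapsto A(s,u)$ agrees with a polynomial of degree at most $\Delta$.

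**Column Tests.** For each $s$, the map $u\mapsto A(s,u)$ agrees with a polynomial of degree at most $\Delta$, and $A(s,0)$ is valid at $y(s,0)$.

The protocol uses $t=(6\ell+1)(3\ell+4)$ provers. Each test is a function of the questions and answers in its row or column.

The grid comes from the low-degree test of Rubinfeld and Sudan [RS96]. To prove soundness, we search for a correct line followed by an incorrect one, as the referee does in the games of Feige and Kilian [FK97]. Our verifier cannot run this search, since it has one round and does not know the correct lines. We run it in the analysis, by moving the origin. No single test can notice the move.

**Theorem 8.** *If $w\in L$, then deterministic non-communicating provers make GridCertify accept with probability $1$. If $w\notin L$, its value is at most $1-1/(16\ell+4)$, and hence at most $1-1/t$.*

*Proof.* For $w\in L$ the provers answer according to $A^*$. By Lemma 7, each has the information it needs. All tests pass because $y(s,u)$ is affine in each of $s$ and $u$.

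Now let $w\notin L$, and consider a no-signaling strategy that is rejected with probability $\varepsilon$.

*The experiment.* Let $\lambda_s$ be the coefficients with $f(0)=\sum_s\lambda_sf(s)$ for all $f$ of degree at most $3\Delta$. Define the decoded record
$$(\hat C,\hat Q)=\sum_s\lambda_sA(s,0).$$
Given $J_1,\dots,J_v$, call $\hat C_{v,a}$ *correct* if it equals $h_{\operatorname{pos}(J_1,\dots,J_v;a)}$. For $v=0,\dots,\ell-1$, let $J_{v+1}$ be the least $a<B$ such that $\hat C_{v,a}$ is correct and $\hat C_{v,a+1}$ is not. If there is none, let $J_{v+1}=0$. Note that $J$ is a function of $\sigma$ and the answers alone.

We question the provers with origin $o=\mathbf e(J)$. This is an adaptive experiment: the questions at level $v$ require only $J_1,\dots,J_v$, which are determined by the lower levels. All other provers are questioned afterwards.

*Each test fails with probability at most $\varepsilon$.* Consider column $s$. Modify the experiment by drawing a uniform $\tilde\rho$ and setting $\rho=\tilde\rho-\mathbf e(J)/s$. The questions at level $v$ still require only $J_1,\dots,J_v$. For fixed $\sigma$ and fixed answers, the map $\tilde\rho\mapsto\rho$ is a translation. So, by Fact 2, the joint distribution of questions and answers is unchanged.

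Column $s$ now consists of the points $s\tilde\rho+u(\rho'+s\rho'')$. Its questions depend on no answers and are distributed as in the protocol. We may ask them first, so the test fails with the same probability as in the protocol. For row $u\ne0$, argue in the same way with $\rho'=\tilde\rho'-\mathbf e(J)/u$.

*If all tests pass, an incorrect line takes the correct value at its hidden point.* The column tests express $A(s,0)$ as a linear combination of the $A(s,u)$ with $u\ne0$, with coefficients independent of $s$. By the row tests, $A(s,0)$ therefore agrees with a polynomial in $s$ of degree at most $\Delta$.

Substitute this polynomial and $y(s,0)$ into (V1)–(V3). The resulting equations have degree at most $3\Delta$ in $s$ and hold at $3\Delta+1$ points, so they hold at $s=0$. Thus the decoded record is valid at $\mathbf e(J)$.

By (V1) and $h_T(2)=0$, the entry $\hat C_{0,0}$ is correct and $\hat C_{0,B}$ is not. By (V2), the choice of $J$ and induction, the same holds at every level. So there is an $a\in\{1,\dots,B\}$ such that $\hat C_{\ell,a-1}$ is correct and $\hat C_{\ell,a}$ is not. The right side of (V3) vanishes at $\mathbf e(J)$. Comparing with (1), we obtain
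$$\hat C_{\ell,a}\ne h_{\operatorname{pos}(J;a)}\qquad\text{and}\qquad\hat C_{\ell,a}(\theta_a)=h_{\operatorname{pos}(J;a)}(\theta_a).\tag{2}$$

*This is unlikely.* Fix digits $J^0$ and an index $a$. By the formula in Fact 2, the probability that $J=J^0$ and (2) holds is at most the probability of (2), with $J^0$ in place of $J$, in the experiment with fixed origin $\mathbf e(J^0)$.

In that experiment, $\hat C_{\ell,a}$ is computed from provers whose questions depend only on $\rho$ and $\sigma_{a\bmod2}$. By no-signaling and Lemma 5, $\theta_a$ is independent of the pair $(\hat C_{\ell,a},h_{\operatorname{pos}(J^0;a)})$. So (2) has probability at most $3d/(|\mathbb F|-3)$.

There are $T$ pairs $(J^0,a)$. Hence $1-(8\ell+2)\varepsilon\le3dT/(|\mathbb F|-3)\le1/2$. ∎

## 5 NSCertify and a Matching Upper Bound

Running independent copies of a game on disjoint sets of provers multiplies the errors. So it suffices to construct a test that uses a constant number $g$ of provers and has error close to $k^{-g}$. We obtain it by choosing these $g$ provers at random. The strategy must then also be prepared for all remaining provers to take part in the same test.

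### 5.1 Random Groups

Let $G$ be the game of GridCertify, with $t\le k$ provers. A *role* is one of the $\tau=t+2$ sets $\emptyset,\{1\},\dots,\{t\},[t]$.

To question a set of provers *as a group*, draw $R$ independent question tuples $q^1,\dots,q^R$ of $G$. Each prover $x$ gets an independent uniform role $S_{x,r}$ for each coordinate $r\in[R]$. It receives its roles and the questions $q^r_i$ with $i\in S_{x,r}$, and it answers each of them. We use the following terms:

- A prover is *blank* at $r$ if its role there is $\emptyset$, and *full* at $r$ if its role is $[t]$.
- A prover is *valid* if $G$ accepts its answers at every coordinate where it is full.
- Two provers *conflict* at $r$ if they give different answers for the same $q^r_i$.
- $N(z)$ is the set of valid provers other than $z$ that conflict with $z$ nowhere.

Blank coordinates and decoding relative to a reference answer are ideas from [FK00, IKW12].

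**Lemma 9.** *For every $g\ge2$ there are $R=k^{O(g)}$ and $M=O(gt^2\log k)$ with the following property. If $\omega(G)\le1-1/t$ and at most $k$ no-signaling provers are questioned as a group, then*
$$\beta:=\Pr\bigl[\,|N(z)|\ge M\text{ for some }z\,\bigr]\le k^{-g}.$$

*Proof.* Put
$$\eta=\frac1{21\tau^2k^{g+1}},\qquad b=\Bigl\lceil\tau\ln\frac{\tau k^3}\eta\Bigr\rceil,\qquad M=2\tau b,\qquad R=\Bigl\lceil\frac{k^2b}{\eta^2}\Bigr\rceil.$$
Consider three events:

- **(a)** For every $z$, any two members of $N(z)$ conflict at fewer than $b$ coordinates.
- **(b)** For every set $X$ of at least $b$ provers, all roles occur in $X$ at all but $2\eta R$ coordinates.
- **(c)** For every $z$ and every set $X\not\ni z$ of at least $M$ provers, there are at least $R/(4\tau)$ coordinates at which $z$ and at least $b$ members of $X$ are blank.

For (a), fix distinct provers $x,y,z$. By no-signaling, the set of coordinates at which $x$ and $y$ conflict is independent of the roles of $z$. If $z$ is full at one of them, it conflicts with $x$ or with $y$. So (a) fails with probability at most $k^3e^{-b/\tau}\le\eta$.

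Events (b) and (c) concern only the roles. In (b), some role is missing at a given coordinate with probability at most $\tau e^{-b/\tau}\le\eta$. In (c), Chebyshev's inequality shows that a given coordinate qualifies with probability at least $(1-2/b)/\tau\ge1/(2\tau)$. By Hoeffding's inequality, (b) and (c) both hold except with probability $(k+1)2^ke^{-2\eta^2R}\le\eta$.

Now draw an independent uniform $r\in[R]$. Let $E$ be the event that some prover $z$ is blank at $r$ together with at least $b$ members of $N(z)$. By (c),
$$\Pr[E]\ge(\beta-\eta)/(4\tau).$$
When $E$ holds, take the first such $z$. For $i\in[t]$, let $a_i$ be the answer at $r$ of the first member of $N(z)$ with role $\{i\}$ at $r$. If there is no such member, let $a_i$ be a default answer.

Suppose that all roles occur in $N(z)$ at $r$ and that no two members of $N(z)$ conflict at $r$. Then $(a_1,\dots,a_t)$ agrees with a valid prover that is full at $r$, so $G$ accepts it. Under (a) and (b), this supposition fails for at most $2\eta R+k^2b\le3\eta R$ coordinates, for each $z$ with $|N(z)|\ge b$. Hence
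$$\Pr[E\text{ and }G\text{ rejects }(q^r,a)]\le2\eta+3k\eta\le5k\eta.$$

On the other hand, condition on $r$, all roles, all $q^{r'}$ with $r'\ne r$, and the answers of the provers that are blank at $r$. These data determine $E$ and $z$. The questions of those provers do not involve $q^r$, so by no-signaling $q^r$ still has its original distribution.

Given these data, the questions of the provers with role $\{i\}$ at $r$ depend only on $q^r_i$. Moreover, $a_i$ is a function of their answers, because their validity and their conflicts with $z$ involve only other coordinates. By Fact 2, the tuple $(a_1,\dots,a_t)$ comes from a no-signaling strategy for $G$. It is therefore rejected with probability at least $1/t$.

It follows that $\Pr[E]\le5kt\eta$, and so $\beta\le\eta+20k\tau t\eta\le k^{-g}$. ∎

**The Protocol.** Fix a constant $g\ge4$, and instantiate GridCertify with $\ell=\lceil k^{1/(6g)}\rceil$. NSCertify chooses $\lfloor(g-1)k/g^2\rfloor$ disjoint ordered groups of $g$ provers uniformly at random. It questions the groups independently and sends a dummy question to the unused provers. It accepts if, in every group, the last $g-1$ members belong to $N(z)$, where $z$ is the first member.

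The verifier runs in polynomial time because $R=k^{O(g)}$. If $w\in L$, the provers answer every question using the deterministic strategy of Theorem 8, and are always accepted.

**Lemma 10.** *If $w\notin L$ and $k$ is large enough in terms of $g$, then NSCertify has value at most $k^{-(1-4/g)k}$.*

*Proof.* We have $t=O(k^{1/(3g)})$. So for large $k$ we have $t\le k$ and $gM\le k^{1/g}/2$.

Choose the groups one after another, and condition on the members, questions and answers of the earlier groups. At least $k/g+1$ provers remain, and their strategy is no-signaling. Hence the probability that the next group passes is unchanged if we question *all* remaining provers as a group, and only afterwards choose the $g$ members. By Lemma 9, this probability is at most
$$k^{-g}+(gM/k)^{g-1}\le k^{-(g-2)}.$$
Finally, $(g-2)\lfloor(g-1)k/g^2\rfloor\ge(1-3/g)k-g\ge(1-4/g)k$ for $k\ge g^2$. ∎

### 5.2 Approximating the Value

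Now let $G=G_w$ be the game of an arbitrary verifier with $k$ provers. We define a relaxation of $\omega(G)$ that loses a factor of at most $(2k)^k$ and can be computed in polynomial space. It differs from the relaxation used in [LW15, HK20] by taking adaptive questions into account.

A *view* $v$ is a set of triples $(i,q,a)\in[k]\times\mathcal Q\times\mathcal A$ with distinct provers $i$. It is *complete* if $|v|=k$. Let $\mu$ be a nonnegative function on complete views. Set $\mu^\uparrow=\mu$ on complete views, and otherwise
$$\mu^\uparrow(v)=\max_{(i,q)}\sum_a\mu^\uparrow\bigl(v+(i,q,a)\bigr),$$
where $i$ ranges over the provers not in $v$. Define $\mu^\downarrow$ in the same way with $\min$. Put
$$\|\mu\|=\mu^\uparrow(\emptyset),\qquad\operatorname{win}(\mu)=\sum_{q,a}\pi(q)V(q,a)\mu(q,a),\qquad\omega^+(G)=\max_{\|\mu\|\le1}\operatorname{win}(\mu).$$
If $\|\mu\|\le1$, then $\sum_a\mu(q,a)\le1$ for every $q$. For a no-signaling strategy $P$, the number $P^\uparrow(v)$ is the marginal probability of $v$. So $\omega\le\omega^+\le1$.

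Let $f$ be a function on views, and let $W$ be a set of pairs $(i,q)$ whose provers are distinct and not in $v$. Define
$$I_f(v,W)=\sum_{C\subseteq W}(-1)^{|C|}\sum_{b\in\mathcal A^C}f\bigl(v+(C,b)\bigr).$$
Call $\varphi\ge0$ *decreasing* if $\sum_a\varphi(v+(i,q,a))\le\varphi(v)$ always holds. For such $\varphi$, put $\tilde\varphi(v)=(2k)^{-|v|}\varphi(v)$.

**Lemma 11.**

1. *If $I_f\ge0$ everywhere, then $\operatorname{win}(f)\le f(\emptyset)\,\omega(G)$.*
2. *If $\varphi$ is decreasing, then $I_{\tilde\varphi}(v,W)\ge\tilde\varphi(v)/3$.*
3. *$\omega^+(G)\le(2k)^k\omega(G)$.*

*Proof.* (1) Allow an additional answer $\bot$. Give weight $I_f(v,W)$ to the outcome in which the provers of $W$ answer $\bot$ and the others answer as in $v$. The definition gives
$$I_f\bigl(v,W+(i,q)\bigr)+\sum_aI_f\bigl(v+(i,q,a),W\bigr)=I_f(v,W).$$
So summing over the answer of a prover removes the dependence on its question, and the total weight is $f(\emptyset)$. The weights are thus $f(\emptyset)$ times a no-signaling strategy. A complete view $v$ has weight $f(v)$. Replacing $\bot$ by a fixed answer proves the claim.

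(2) The term of $C$ has magnitude at most $(2k)^{-|C|}\tilde\varphi(v)$. The sum of these factors over $C\ne\emptyset$ is at most $(1+\frac1{2k})^k-1<2/3$.

(3) The function $\varphi=\mu^\uparrow$ is decreasing. By (2), we can apply (1) to $f=\tilde\varphi$. ∎

Let $N=2^{\operatorname{poly}(n)}$ be an upper bound on $(2k|\mathcal Q||\mathcal A|)^{k+1}$. The next two lemmas are proved in Appendices A and B.

**Lemma 12.** *Let $H$ be a set with $|H|\le N$ and a map $h\mapsto\bar h$ onto the complete views. Let $c_h,x_h\in[2^{-S},1]$ for some $S=2^{\operatorname{poly}(n)}$. Suppose that $\operatorname{Val}(\mu)=\sum_hc_h\min(x_h,\mu(\bar h))$ is at most $1$ whenever $\|\mu\|\le1$. Then, for $\varepsilon\ge2^{-\operatorname{poly}(n)}$, a real program of depth $\operatorname{poly}(n,1/\varepsilon)$ computes $\mu$ with $\|\mu\|\le1$ and $y$ with $0\le y\le c$ such that*
$$\max_{\|\mu'\|\le1}\sum_hy_h\mu'(\bar h)+\sum_h(c_h-y_h)x_h\le\operatorname{Val}(\mu)+\varepsilon.\tag{3}$$

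The left side of (3) is at least $\operatorname{Val}(\mu')$ whenever $\|\mu'\|\le1$. So $\mu$ is optimal up to $\varepsilon$.

**Lemma 13.** *A real program of depth $n^{O(k^2)}$ computes $\omega(G_w)$ up to an additive error of $1/4$.*

### 5.3 Main Theorem

**Theorem 1.** *Let $k\geq 2$ be polynomially bounded and computable in polynomial time.*

1. *$\mathsf{MIP}^{\rm ns}\bigl[k,\tfrac12,\tfrac14(2k)^{-k}\bigr]\subseteq\mathsf{PSPACE}$.*
2. *For every $\delta\in(0,1)$ there are $\alpha>0$ and $k_0$ such that, if $k\ge k_0$,*
$$\mathsf{ALT}(n^{k^\alpha})\subseteq\mathsf{MIP}^{\rm ns}\bigl[k,1,k^{-(1-\delta)k}\bigr].$$
3. *If $k=O(\log n/\log\log n)$, then $\mathsf{NS}[k]=\mathsf{PSPACE}$.*
4. *If $k=\omega(\log n/\log\log n)$, then*
$$\mathsf{ALT}(n^{k^{1/48}})\subseteq\mathsf{NS}[k]\subseteq\mathsf{ALT}(n^{O(k^2)}),$$
*and $\mathsf{NS}[k]\ne\mathsf{PSPACE}$ unless $\mathsf E\subseteq\mathsf{DSPACE}(2^{o(n)})$.*

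*Proof.* (1) By Lemma 11, $\omega^+\ge1/2$ for $w\in L$ and $\omega^+\le1/4$ otherwise. Apply Lemma 12 with $H$ the set of complete views, $x_h=1$, $\varepsilon=1/32$ and
$$c_{(q,a)}=\tfrac12\Bigl(\pi(q)V(q,a)+\tfrac1{16N}\Bigr).$$
Then $2\operatorname{Val}(\mu)$ is within $1/16$ of $\omega^+$. Fact 3 gives $L\in\mathsf{ALT}(1)=\mathsf{PSPACE}$.

(2) Use Lemma 10 with $g=\lceil4/\delta\rceil$ and $\alpha=1/(6g)$.

(3) Here $(2k)^k\le\operatorname{poly}(n)$, so (1) applies for all large $n$. Conversely, $\mathsf{PSPACE}$ has two-prover protocols with perfect completeness and exponentially small no-signaling soundness error [IKM09].

(4) Here $k^{-k/2}$ is negligible, so (2) with $\delta=1/2$ gives the first inclusion. Lemma 13 and Fact 3 give the second.

The first inclusion implies $\mathsf{DTIME}(2^{(\log n)^{1.01}})\subseteq\mathsf{NS}[k]$. If this class lies in $\mathsf{PSPACE}$, then padding inputs of length $n$ to length $2^{O(n^{1/1.01})}$ gives $\mathsf E\subseteq\mathsf{DSPACE}(2^{o(n)})$. ∎

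## 6 Conclusion

We located the soundness error at which $k$ no-signaling provers become able to certify more than polynomial space: it is $k^{-(1+o(1))k}$. For negligible error, this raises the bound of Holden and Kalai from $O(\sqrt{\log n})$ to $O(\log n/\log\log n)$ provers, and shows that the new bound is the right one. The latter statement needs a complexity assumption, since $\mathsf{PSPACE}\neq\mathsf{EXP}$ is open. All inclusions in Theorem 1 are unconditional. For example, polylogarithmically many provers capture exactly $\mathsf{ALT}(2^{\operatorname{polylog}n})$.

Above the threshold, our two bounds differ by a polynomial in $k$, and we leave the exact exponent open. Also, our honest provers run in time $2^{\operatorname{poly}(n)}$. Unlike [KRR14, CKPE26], we have not tried to make them efficient.

## A Proof of Lemma 12

We adapt the truncated multiplicative gradient method of Allen-Zhu and Orecchia [AO15] to the nested norm $\|\cdot\|$. Let $\zeta$ be a sufficiently small constant multiple of $\varepsilon^2$.

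**Smoothing.** Put $w_h=c_hx_h$. For $z,z'\in\mathbb R_{\ge0}^H$, define
$$\mu_z(v)=\max_{\bar h=v}x_hz_h,\qquad F(z,z')=\max\bigl(\max_hz_h,\;\|\mu_{z'}\|\bigr).$$
The function $F$ is built from sums and at most $k+2$ levels of maxima, each with at most $N$ arguments. Replace every maximum by the $\ell_p$-norm, where $p=\lceil(k+2)\ln N/\zeta\rceil$. The result $F_p$ is convex and homogeneous, and $F\le F_p\le e^\zeta F$.

Let $M(z)=F_p(z,z)$. Then
$$M(z)\le1\quad\Longrightarrow\quad\|\mu_z\|\le1\ \text{ and }\ w\cdot z\le\operatorname{Val}(\mu_z)\le1.\tag{4}$$
By homogeneity, $w\cdot z\le M(z)$ for all $z$.

For positive $z$, let $g=M\nabla M$. Euler's identity gives $g\cdot z=M^2$. By the chain rule, each partial derivative of $M$ is a positive combination of products of at most $k+2$ factors of the form $(\text{argument}/\text{norm})^{p-1}$. So if each coordinate of $z$ changes by a factor within $e^{\pm2\eta}$, then each $g_h$ changes by a factor within $e^{\pm\kappa\eta}$, where $\kappa=4(k+3)p$.

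**Iteration.** Put $K=\ln(6N)$, $\eta=\zeta^2/(36\kappa K)$ and $R=\lceil K/(\eta\zeta^2)\rceil$. Start from $z=\mathbf 1/M(\mathbf 1)$, whose entries are at least $1/(2N)$. Repeat $R$ times, for all $h$ in parallel:
$$z_h\leftarrow z_h(1+\eta\xi_h),\qquad\xi_h=\max(-1,\;1-g_h/w_h)\in[-1,1].$$
Consider
$$\Psi=w\cdot z-M^2/2,\qquad\Gamma=\sum_hz_h\xi_h(w_h-g_h).$$
Every term of $\Gamma$ is nonnegative. Integrating $\nabla\Psi=w-g$ along one step shows that $\Psi$ increases by at least $\eta\Gamma-2\kappa\eta^2M^2$.

Initially $M=1$ and $\Psi\ge-1/2$. As long as $M\le3$, the error terms add up to at most $18\kappa\eta^2R\le1$, so the next iterate has $\Psi\ge-3/2$. Since $\Psi\le M-M^2/2$, that iterate again has $M\le3$. Hence $M\le3$ throughout. Since also $\Psi\le1/2$, the average of $\Gamma$ over the $R$ steps is at most $2/(\eta R)\le2\zeta^2$.

Below, $\operatorname{avg}$ denotes the average over these steps, and $\bar M=\operatorname{avg}M$.

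**The vector $\mu$.** If $g_h>(1+\zeta)w_h$, then $\xi_h\le-\zeta$. Therefore
$$M^2-w\cdot z=\sum_hz_h(g_h-w_h)\le\zeta\,w\cdot z+\Gamma/\zeta.$$
Let $z^*=(\operatorname{avg}z)/\bar M$ and $\mu=\mu_{z^*}$. Averaging the last inequality gives $\bar M^2\le\bar M\,(w\cdot z^*)+5\zeta$. By convexity, $M(z^*)\le1$. So (4) yields $\|\mu\|\le1$ and
$$\bar M\le\operatorname{Val}(\mu)+\sqrt{5\zeta}.$$

**The vector $y$.** Each $z_h$ ends at a value at most $M\le3$, so it grows by a factor of at most $6N$. Since $\ln(1+\eta\xi)\ge\eta\xi-\eta^2$, we get $\operatorname{avg}\xi_h\le K/(\eta R)+\eta\le\zeta$. Thus $\operatorname{avg}g_h\ge(1-\zeta)w_h$.

Write $\operatorname{avg}g=\alpha+\beta$, where $\alpha$ and $\beta$ are the averages of $M\nabla_zF_p$ and $M\nabla_{z'}F_p$ at the points $(z,z)$. Convexity and homogeneity give
$$\alpha\cdot u+\beta\cdot u'\le\bar M\,F_p(u,u')\qquad\text{for all }u,u'\ge0.$$
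For $\|\mu'\|\le1$, take $u=\mathbf 1$ and $u'_h=\mu'(\bar h)/x_h$. Then
$$\sum_h\alpha_h+\sum_h\beta_h\mu'(\bar h)/x_h\le e^\zeta\bar M.$$
Set $y_h=\min\bigl(c_h,\;\beta_h/((1-\zeta)x_h)\bigr)$. Since $(1-\zeta)c_hx_h\le\alpha_h+\beta_h$, we have $(c_h-y_h)x_h\le\alpha_h/(1-\zeta)$. So the left side of (3) is at most
$$e^\zeta\bar M/(1-\zeta)\le\operatorname{Val}(\mu)+O(\sqrt\zeta).$$

Each step has depth $\operatorname{poly}(n)$, and $R=\operatorname{poly}(n,1/\varepsilon)$. All $z_h$ stay in $[2^{-R}/(2N),3]$, so the magnitudes are as required of a real program. ∎

## B Proof of Lemma 13

We express $\omega(G)$ as the value of a zero-sum game in sequence form [KMS94]. We solve it one level at a time, with a separate learner at each node as in [ZJBP07].

**The zero-sum game.** Consider the tree of depth $2k$ in which Min repeatedly chooses a new prover and a question, and Max chooses the answer. A leaf $h$ determines a complete view $\bar h$. A *behavior* at a node is a distribution on its children.

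Given behaviors at all nodes, let $x(u)$ and $c(u)$ be the products of the probabilities of Max and of Min, respectively, on the path to the node $u$. Then $\sum_uc(u)x(u)=1$ over the nodes of any fixed depth. Let $c_0$ describe the behavior of Min that questions the provers in order according to $\pi$.

A strategy of Max is a pair $(x,\mu)$ with $\|\mu\|\le1$. A strategy of Min is a pair $(c,y)$ with $0\le y(h)\le c(h)$ at every leaf. With $\Lambda=1+3(4k)^k$, the payoff is
$$U=\sum_hc_0(h)V(\bar h)x(h)-\Lambda\sum_hy(h)\bigl(x(h)-\mu(\bar h)\bigr).$$
Both strategy sets are convex, also when the behaviors above a given depth are fixed. The payoff is affine in each strategy.

**Its value is $\omega(G)$.** A no-signaling strategy $P$ gives a strategy of Max with $x(h)=\mu(\bar h)=P(\bar h)$. Its payoff is $\operatorname{win}(P)$.

Conversely, fix $(x,\mu)$ and let
$$\delta=\max_c\sum_hc(h)\bigl(x(h)-\mu(\bar h)\bigr)_+.$$
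The first sum in $U$ is at most $\operatorname{win}(\mu)+\delta$, so Min can enforce $U\le\operatorname{win}(\mu)+\delta-\Lambda\delta$. Moreover,
$$\mu^\downarrow(\emptyset)=\min_c\sum_hc(h)\mu(\bar h)\ge1-\delta.$$

The function $\varphi=\mu^\uparrow-\mu^\downarrow$ is decreasing, vanishes on complete views, and has $\varphi(\emptyset)\le\delta$. Each inner sum in $I_{\mu^\uparrow}(v,W)$ lies between $\mu^\downarrow(v)$ and $\mu^\uparrow(v)$. For $W\neq\emptyset$, half of these sums have each sign. Hence $I_{\mu^\uparrow}(v,W)\ge-2^k\varphi(v)$ for all $W$.

By Lemma 11(2), the function $f=\mu^\uparrow+3(4k)^k\tilde\varphi$ satisfies $I_f\ge0$. Lemma 11(1) gives $\operatorname{win}(\mu)\le\omega(G)+3(4k)^k\delta$. So Min can enforce $U\le\omega(G)$.

**Solving it.** The *gap* of a pair $(X,Y)$ of strategies is $\max_{X'}U(X',Y)-\min_{Y'}U(X,Y')$. Let $\varepsilon=1/(8k+4)$. We define procedures $\mathrm{Solve}_j$ for $j=2k,\dots,0$. Given positive behaviors at all nodes of depth less than $j$, the procedure $\mathrm{Solve}_j$ returns a pair with gap at most $\varepsilon_j=(2k-j+1)\varepsilon$ in the game restricted to these behaviors.

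For $j=2k$, the vectors $x$ and $c$ are fixed. The gap is $\Lambda$ times the difference between the left side of (3) and $\operatorname{Val}(\mu)$. So we apply Lemma 12 with accuracy $\varepsilon/\Lambda$.

For $j<2k$, the procedure runs $R$ rounds. In round $r$ it chooses behaviors $\beta_r$ at depth $j$ and obtains $(X_r,Y_r)$ from $\mathrm{Solve}_{j+1}$. Consider the player who moves at depth $j$. Let $f_r(\beta)$ be the payoff of this player's best response to the opponent's strategy of round $r$, subject to using $\beta$ at depth $j$. The subtrees are optimized separately, so
$$f_r(\beta)=\mathrm{const}_r+\sum_{u\text{ at depth }j}\nu(u)\sum_{b\text{ child of }u}\beta(b\mid u)\,\phi_r(b),\qquad|\phi_r(b)|\le1.$$
The weights $\nu$ are as follows:

- For Min, take $\nu(u)=\Lambda c(u)x(u)$. The bound on $\phi_r$ follows from $(x(h)-\mu(\bar h))_+\le x(h)$.
- For Max, take $\nu(u)=x(u)(c_0(u)+\Lambda c(u))$. The bound follows from $y\le c$, and the optimization over $\mu$ contributes only to the constant.

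In both cases $\nu$ does not depend on $r$, and $\sum_u\nu(u)\le1+\Lambda$. The $\phi_r$ are computed by backward induction in depth $\operatorname{poly}(n)$.

At each node $u$, choose $\beta_r(\cdot\mid u)$ by multiplicative weights. Its average regret is $O(\sqrt{\log N/R})$ [FS99], and its probabilities are at least $e^{-O(R)}/N$. For a suitable $R=O(\Lambda^2\log N/\varepsilon^2)$, the average regret with respect to the $f_r$ is therefore at most $\varepsilon$.

The procedure returns the averages $(\bar X,\bar Y)$. If Min moves at depth $j$, then
$$\max_XU(X,\bar Y)\le\operatorname{avg}f_r(\beta_r)+\varepsilon_{j+1}\le\min_\beta\operatorname{avg}f_r(\beta)+\varepsilon_j\le\min_YU(\bar X,Y)+\varepsilon_j.$$
The case of Max is symmetric.

The payoff of the pair returned by $\mathrm{Solve}_0$ is within $\varepsilon_0=1/4$ of $\omega(G)$. Since $k\le\operatorname{poly}(n)$, the total depth is $R^{2k}\operatorname{poly}(n,\Lambda)=n^{O(k^2)}$, and the size is $2^{\operatorname{poly}(n)}$. ∎
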